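\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\sL}{\mathsf L}
\newcommand{\st}{\mathsf s}
\newcommand{\be}{\mathbf e}

\begin{document}
\title{Weighted and multiplicative approximation on manifolds without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the convergence case of Gallagher's general theorem on simultaneous approximation for every smooth nondegenerate submanifold of $\R^n$, with no monotonicity assumption. The shape and size of the target may change arbitrarily with the denominator. For smooth manifolds, this removes monotonicity from the Khintchine type theorem of Beresnevich and Yang and from its weighted and multiplicative extensions, and allows an inhomogeneous shift. The main step is a bound for the number of pairs of integer linear forms along a curve whose critical values nearly agree modulo one.
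\end{abstract}
\maketitle

\section{Introduction}

\subsection{Convergence theorems on manifolds}
Let $\|\cdot\|$ be the distance to the nearest integer and $|\cdot|$ Lebesgue measure. Call $D\subset[0,\frac12]^n$ a \emph{lower set} if it contains the box $\prod_j[0,u_j]$ whenever it contains $u$. These sets were introduced into the subject by Gallagher \cite{Ga}. Given lower sets $\mathcal D=(D_q)_{q\ge1}$ and $\gamma\in\R^n$, let $\mathcal S(\mathcal D,\gamma)$ be the set of $y\in\R^n$ such that
\[
(\|qy_1-\gamma_1\|,\dots,\|qy_n-\gamma_n\|)\in D_q\quad\text{for infinitely many }q.
\]
Cubes give the setting of Khintchine's theorem, boxes give weighted approximation, and the sets $u_1\cdots u_n<\psi(q)$ give multiplicative approximation. By the Borel--Cantelli lemma, $\mathcal S(\mathcal D,\gamma)$ is null as soon as
\begin{equation}\label{sum}
\sum_{q\ge1}|D_q|<\infty .
\end{equation}
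No relation between the different $D_q$ is needed for this.

\begin{problem}\label{prob}
Let $\cM\subset\R^n$ be a nondegenerate submanifold. Does \eqref{sum} alone imply that almost no point of $\cM$ lies in $\mathcal S(\mathcal D,\gamma)$?
\end{problem}

As in \cite{KM}, $\cM$ is \emph{nondegenerate} if at almost every point the partial derivatives of positive order of a local parametrisation span $\R^n$.

For \textbf{monotonic} targets and $\gamma=0$ much is known. Beresnevich and Yang \cite{BY} settled the case of cubes. Beresnevich, Datta and Yang \cite{BDY} treated boxes and the multiplicative case. Chow, Srivastava, Technau and Yu \cite{CSTY} obtained the multiplicative theorem for $C^\infty$ manifolds independently. These proofs count rational points over a whole dyadic range of denominators, which is why they need monotonicity.

For \textbf{arbitrary} targets, the results in the literature that we know of concern cubes and special manifolds. Manifolds of dimension at least two satisfying curvature conditions are covered by \cite{DRV,BVVZ,Si}. Simmons \cite{Si} asked about planar curves, and Huang \cite{Hu} settled the parabola. Affine coordinate subspaces give counterexamples in the degenerate case \cite{Ji}. Counting for each denominator separately is not enough in general. Indeed, Chen, Srivastava and Technau \cite{CST} show that, for large $n$, the expected bound for the integer points within $\delta$ of the $q$th dilate of a curve holds only down to about $\delta=q^{-4/n^2}$, whereas $\delta=q^{-1/n}$ is needed.

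We solve Problem~\ref{prob} for all smooth, that is $C^\infty$, manifolds.

\begin{theorem}\label{main}
Let $n\ge2$, let $\cM\subset\R^n$ be a smooth nondegenerate submanifold and let $\gamma\in\R^n$. If the lower sets $D_q$ satisfy \eqref{sum}, then almost no point of $\cM$ lies in $\mathcal S(\mathcal D,\gamma)$.
\end{theorem}

\begin{corollary}
Let $\psi,\psi_1,\dots,\psi_n:\mathbb N\to(0,1)$ be arbitrary functions. For almost every $y\in\cM$ the following hold.
\begin{enumerate}
\item If $\sum_q\psi_1(q)\cdots\psi_n(q)<\infty$, then only finitely many $q$ satisfy $\|qy_j-\gamma_j\|<\psi_j(q)$ for all $j$.
\item If $\sum_q\psi(q)(\log(2/\psi(q)))^{n-1}<\infty$, and in particular if $\sum_q\psi(q)(\log q)^{n-1}<\infty$, then only finitely many $q$ satisfy $\prod_j\|qy_j-\gamma_j\|<\psi(q)$.
\end{enumerate}
\end{corollary}

Condition \eqref{sum} is sharp already for monotonic boxes, by the divergence theorem of \cite{BDY}. We do not prove a divergence theorem. We also assume more smoothness than \cite{BY,BDY}, which need only the derivatives that occur in the nondegeneracy condition.

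\subsection{Rational points with prescribed denominators}
Theorem~\ref{main} rests on the following estimate, which is uniform in the set of denominators.

\begin{theorem}\label{quant}
Let $n\ge2$, let $I$ be a compact interval and let $f:I\to\R^n$ be smooth. Suppose that no nonempty subfamily of $f_1',\dots,f_n'$ has a Wronskian that vanishes somewhere on $I$. Then there is $\kappa>0$ with the following property. If $Q\ge2$, $H_j\ge1$, $\Pi:=H_1\cdots H_n\le Q^{1+1/(2n)}$, $\gamma\in\R^n$ and $A\subset\Z\cap(Q,2Q]$, then
\[
\big|\{x\in I:\ \exists\,q\in A\text{ with }\|qf_j(x)-\gamma_j\|\le1/H_j\text{ for all }j\}\big|\ll_f\frac{\#A}{\Pi}+Q^{-\kappa}.
\]
\end{theorem}

We discard a special part of the curve by quantitative non-divergence, following \cite{BY}, and use Fourier analysis on the rest, as in \cite{SST}. The large sieve then leads to a counting problem in a two-parameter family of lattices of rank $2n+1$, for which an almost sharp first moment is required. We obtain it by studying an extremal configuration of rational subspaces. The control of subspaces of all dimensions through sums and intersections comes from Eskin, Margulis and Mozes \cite{EMM1}. The exceptional subspaces of \S\ref{diag} play a role similar to the quasi-null subspaces of \cite{EMM2}.

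\subsection{Proof of Theorem~\ref{main} modulo Theorem~\ref{quant}}
First let $f$ be as in Theorem~\ref{quant}. Let $Q$ and the $H_j$ run over powers of $2$, let $Q<q\le2Q$, and put $u_j=\|qf_j(x)-\gamma_j\|$.

If $\prod u_j<Q^{-1-1/(4n)}$, then $u$ lies in one of $O(\log^nQ)$ boxes $\prod[0,1/H_j]$ with $\Pi\asymp Q^{1+1/(4n)}$. For these boxes we take $A=\Z\cap(Q,2Q]$. Otherwise $u$ lies in one of $O(\log^nQ)$ cells $\prod(1/2H_j,1/H_j]$ with $\Pi\le Q^{1+1/(4n)}$. For each such cell let $A$ consist of those $q$ for which $D_q$ meets it. If $D_q$ meets a cell, it contains that cell scaled by $\frac12$, and the scaled cells are disjoint. Hence the $x$ with $u\in D_q$ for some $q\in(Q,2Q]$ have measure
\[
\ll\sum_{Q<q\le2Q}|D_q|+(\log Q)^n\big(Q^{-\kappa}+Q^{-1/(4n)}\big).
\]
The Borel--Cantelli lemma proves the theorem for $f(I)$.

In general we use the fibering argument of Sprind\v zuk (see \cite{Be}). Let $F$ parametrise $\cM$, and suppose its derivatives of orders $1,\dots,l$ span $\R^n$ at $x_0\in\R^d$. Put $\xi(s)=(s^{e_1},\dots,s^{e_d})$ with $e_i=(l+1)^{d+1}+(l+1)^{i-1}$. Monomials of degree at most $l$ become distinct powers of $s$, all lower than those arising from higher degrees. So $1$ and the coordinates of $F(x_0+\xi(s))$ have linearly independent Taylor series, and each Wronskian in Theorem~\ref{quant} has a nonzero derivative of some order at $s=0$. For all $x$ near $x_0$, the Wronskians of $s\mapsto F(x+\xi(s))$ therefore have finitely many zeros in a fixed neighbourhood of $0$. The case of curves and Fubini's theorem complete the proof. \qed

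\section{Preliminaries}

\subsection{Notation and conventions}
From now on $Q$ is large, $\ell=\log Q$, and $\ve>0$ is small in terms of $n$. Let $I_0$ be an interval of length $Q^{-\ve}$ centred in $I$. We replace $f$ by its Taylor polynomial of degree $\lceil n^2/\ve\rceil$ at the centre, which changes it by $O(Q^{-4})$ on $I_0$. All functions below are thus polynomials of bounded degree. In particular they have boundedly many monotone pieces, and their supremum on an interval controls their derivatives and their size on bounded dilates of it.

Constants in $O(\cdot)$ and $\ll$ may depend on $f$ and $\ve$, except that those in $O(\ve\ell)$ and $Q^{O(\ve)}$ depend only on $n$. We write $A\lesssim B$ for $A\le B+O(\ve\ell)$, and $A_+=\max(A,0)$.

Put $f_0=1$, and let $\sL_j\varphi$ be the Wronskian of $f_0,\dots,f_{j-1},\varphi$. For $\varphi=\sum a_if_i$, the form $\sL_j\varphi$ is a combination of $a_j,a_{j+1},\dots$. For $j\ge1$ it is also a combination of $\varphi',\dots,\varphi^{(j)}$. All coefficients are bounded, and those of $a_j$ and $\varphi^{(j)}$ are $\asymp1$ in modulus near $I_0$.

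\subsection{The generic and special parts}
We use \cite[Theorem~5.2 and Proposition~3.2]{KM} in the following form. Let $\mathsf h(x)$ be an $m\times m$ matrix of polynomials of bounded degree, invertible on the dilate $3^mJ$ of an interval $J$. Suppose that $\sup_{x\in J}\operatorname{covol}(\mathsf h(x)\Lambda)\ge\varrho$ for all primitive subgroups $\Lambda\subset\Z^m$, where $\varrho\le1/m$. Then for $0<\delta\le1$, the $x\in J$ for which $\mathsf h(x)\Z^m$ has a nonzero vector shorter than $\delta\varrho$ have measure $\ll\delta^\alpha|J|$. Here $\alpha>0$ depends only on $m$ and the degree.

Let $k\le n$ and $\iota\in\{0,1\}$. Call $(\beta_\iota,\dots,\beta_k)$ \emph{admissible} if its terms are $O(\ell)$ and it consists of a nondecreasing block followed by nonnegative terms.

\begin{lemma}\label{good}
There is $G\subset3I_0$ with $|3I_0\setminus G|\ll Q^{-\kappa_0}|I_0|$, where $\kappa_0>0$, such that the following holds. For $x\in G$ and every admissible sequence, at most $Q^{O(\ve)}e^{\sum\beta_j}$ nonzero integer combinations $\varphi$ of $f_\iota,\dots,f_k$ satisfy $|\sL_j\varphi(x)|\le e^{\beta_j}$ for $\iota\le j\le k$.
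\end{lemma}

\begin{proof}
Suppose first that $\sum\beta_j=0$, so that all partial sums are nonpositive. Take $\mathsf h=(e^{-\beta_j}\sL_jf_i)$. For a subgroup of rank $m$, the minor formed by the first $m$ rows is $\gg$ the Wronskian of a basis, or of its derivatives if $\iota=1$. Such a Wronskian vanishes to order at most $n^2$ at any point. By compactness of the Grassmannian, its supremum on $3I_0$ is $\gg Q^{-n^2\ve}$.

Apply the quoted theorem with $\delta=Q^{-\ve}$. Up to bounded changes there are $O(\ell^{n+1})$ sequences. So outside a set of the stated measure, all successive minima of all these lattices are $Q^{O(\ve)}$, by Minkowski's theorem. If $\sum\beta_j>0$, compare with the smaller box obtained by decreasing $\beta_\iota$. If $\sum\beta_j<0$, compare with the box obtained by adding a constant to every $\beta_j$.
\end{proof}

Put $J=\lceil\ell^{9/10}\rceil$ and $G_J=G$. Let $G_{g-1}$ be the set of $x\in G_g$ such that $|I'\setminus G_g|\le|I'|/\ell$ for all intervals $I'\ni x$ of length at most $Q^{-2\ve}$. Applying the maximal inequality $J$ times gives
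\begin{equation}\label{special}
|I_0\setminus G_0|\le Q^{-\kappa_0+o(1)}|I_0|.
\end{equation}

\subsection{A lattice of pairs}
For $2\le k\le n$ let $\V_k$ be the space of functions
\[
v(x_1,x_2)=a_0+\sum_{i=1}^2\sum_{j=1}^ka_{ij}f_j(x_i),
\]
with its lattice of integer coefficients. A \emph{state} $\st$ consists of $k$, numbers $h_2\ge\dots\ge h_k\ge0$, a real number $\beta$, and $t_1,t_2\ge0$. Put
\[
y=h_1=h_2,\qquad L=y-\beta,\qquad\alpha_j=y-h_j,\qquad S=h_2+\dots+h_k.
\]
We always require $L\ge2t_i$, and we number the variables so that $t_1\le t_2$. For $z=(x_1,x_2)\in(3I_0)^2$ define
\[
B(z)=\Big\{v\in\V_k:\ |a_{ij}|\le e^{h_j}\ (j\ge2),\quad|v|\le e^\beta\text{ on }\prod_i[x_i-e^{-t_i},x_i+e^{-t_i}]\Big\}.
\]
The indices $j$ with $\beta+jt_i\le h_j$ form an initial segment, the $i$th \emph{chain}. Put $\beta_{ij}=\min(\beta+jt_i,h_j)$. By the two triangularity properties of $\sL_j$, the body $B(z)$ agrees up to bounded dilation with the box given by $|v(z)|\le e^\beta$ and $|\sL_jv(z)|\le e^{\beta_{ij}}$, where $\sL_j$ acts in $x_i$. Here $\sL_jv$ may be replaced by $\partial_i^jv$ inside the chain and by $a_{ij}$ outside it. Put
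\[
U_i=\sum_{j=1}^k(L-\alpha_j-jt_i)_+,\qquad V=\sum_j\beta_{1j}=S+y-U_1,\qquad V^*=\beta+\sum_j\beta_{2j}=S+2y-L-U_2 .
\]
The volume of $B(z)$ is $\asymp e^{V+V^*}$.

For a rational subspace $W$, let $\chi_z(W)$ be the logarithm of the volume of $W\cap B(z)$, normalised so that the integer points of $W$ have covolume one. By Minkowski's theorem, $B(z)$ contains $\asymp\max_We^{\chi_z(W)}$ integer points. The covolume inequality \cite[Lemma~5.6]{EMM1} gives
\begin{equation}\label{super}
\chi_z(W+W')+\chi_z(W\cap W')\ge\chi_z(W)+\chi_z(W')-O(1).
\end{equation}
Call $v$ \emph{pure} if it does not depend on $x_1$. Counting first the vectors $(a_{1j})_j$, and then the pure elements in each fibre, we get from Lemma~\ref{good} that
\begin{equation}\label{obs}
\chi_z(W)\lesssim V_++V^*_+\qquad(z\in G^2).
\end{equation}
If the pure elements of $W\cap B(z)$ lie in the box of another state, then $V^*$ in \eqref{obs} may be replaced by its value for that state.

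\section{Pairs of critical values}

\subsection{The main estimate}
A state has \emph{level} $M\in\{2,3,4\}$ if $L\le10\ell$, if $y\le C_1\ell$ for a large constant $C_1$, and if
\begin{equation}\label{wall}
L\le(M+1)t_1+\alpha_{M+1}\quad\text{when }k>M .
\end{equation}
For $M\ge3$ we also require $k\ge3$. The \emph{wall} is the case of equality in \eqref{wall}.

A \emph{configuration} consists of a state, numbers $\chi$ and $K$, and a nonempty set $Z\subset G^2$ with at most one point in each cell of the $e^{-t_1}\times e^{-t_2}$ grid. Each $z\in Z$ carries a rational subspace $W_z$ of dimension $K$ with $\chi_z(W_z)\ge\chi$. The \emph{cost} of the configuration is $c=t_1+t_2-\log\#Z\ge-O(1)$. Put
\[
\Phi^0=\Lambda_0c,\qquad\Phi^1=S+2y-\mu+\Lambda_1c,\qquad\Phi^2=V+V^*+\Lambda_0c,\qquad\Phi=\max(\Phi^0,\Phi^1,\Phi^2),
\]
where the parameters depend on the level as follows:
\[
\renewcommand{\arraystretch}{1.3}
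\begin{array}{c|c|c|l}
M&\Lambda_0&\Lambda_1&\mu\\\hline
2&1&\frac{13}{10}&\frac{31}{20}L-\frac45t_2\\
3&\frac53&\frac94&\min\{\frac{12}5L-\frac{27}{20}(t_1+t_2)-\frac12\alpha_3,\ L+U_2\}\\
4&3&\frac{25}6&\frac73L-\frac53t_2-\frac12\alpha_3
\end{array}
\]
Since $U_2\ge2L-3t_2$ and $t_2\le L/2$, in each case $\mu\le L+U_2$. Hence $\Phi^1\ge V^*-O(1)$.

\begin{proposition}\label{key}
Every configuration of level $3$ or $4$ satisfies $\chi\lesssim\Phi$. So does every configuration of level $2$ with $Z\subset G_1^2$.
\end{proposition}

Only level $2$ is used in this section. The other levels supply its boundary values.

\subsection{Counting pairs}
Let $H=H_2\ge\dots\ge H_n\ge1$, and put $\Pi_0=H\cdot H_2\cdots H_n$ and $\rho_0=\Pi_0^{-1}H^{-1/2}$.

\begin{proposition}\label{pairs}
Let $Q^{-3}\le r^2\le\rho_0$. Let $N(z)$ count the integral $v\in\V_n$ that depend on both variables and satisfy
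\[
|a_{ij}|\le H_j\ \ (j\ge2),\qquad|v(z)|\le Hr^2,\qquad|\partial_iv(z)|\le Hr .
\]
Then Proposition~\ref{key} implies that $\int_{G_1^2}N(z)\,dz\le Q^{O(\ve)}\Pi_0H^{10/13}r^2$.
\end{proposition}

\begin{proof}
Let $\rho_0\le\rho\le1/H$ and $\rho^{1/2}\le s_i\le\rho^{1/3}$. Consider the level $2$ state with $k=n$, $e^{h_j}=H_j$, $e^\beta=H\rho$ and $e^{-t_i}=s_i$. We claim that, on summing over one point $z\in G_1^2$ from each cell that has one,
\begin{equation}\label{moment}
s_1s_2\sum_z\#\{\text{integral }v\in B(z)\}\le Q^{O(\ve)}\big(1+\Pi_0H^{10/13}\rho+\Pi_0^2H\rho^5(s_1s_2)^{-3}\big).
\end{equation}
Split the sum according to the size $e^\chi$ of the count and the dimension of a maximising subspace. It suffices to bound $\chi-c$. The terms $\Phi^0$ and $\Phi^2$, and the values $0$ and $V+V^*$ in \eqref{obs}, are acceptable. So is the value $V^*\le S+2y-\frac32L$, because $L\ge y$. In the remaining case
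\[
\chi\lesssim S+2y-\tfrac{23}{20}L+\tfrac{13}{10}c\qquad\text{and}\qquad\chi\lesssim S+y-\tfrac12L.
\]
Averaging with weights $\frac{10}{13}$ and $\frac3{13}$ gives $\chi-c\lesssim S+\frac{23}{13}y-L$. This proves \eqref{moment}.

Now split the pairs $(v,z)$ dyadically according to $b_i\asymp\max(|\partial_i^2v(z)|/H,r^{2/3})$, where $b_i\le1$. By symmetry assume $b_1\le b_2$.

\emph{Case $b_1\le\rho_0^{1/3}$.} For fixed $x_1$, Lemma~\ref{good} allows $Q^{O(\ve)}\Pi_0rb_1$ vectors $(a_{1j})_j$. Fix one. Put $\sigma=(\Pi_0H)^{-1/3}\ge r$ and $s=\min(\sigma/b_2,\sigma^{1/2})$. As $x_2\in G$ ranges over an interval of length $s$, the remaining coefficients lie in a translate of a bounded dilate of the box with sides $Hs\sigma,H\sigma,H\sigma/s,H_3,\dots,H_n$. This box has volume one, so there are $Q^{O(\ve)}$ choices.

Each choice is counted on a set of $x_2$ of measure at most $Q^{O(\ve)}rb_2^{-1/2}$. This is clear if $|\partial_2^2v|\asymp Hb_2$. If $b_2\asymp r^{2/3}$, consider an interval of length $u$ that meets $G$ and on which $|v|\le Hr^2$. Lemma~\ref{good} forces $\Pi_0r^4u^{-3}\ge Q^{-O(\ve)}$, so $u\le Q^{O(\ve)}r^{2/3}$.

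The total is $Q^{O(\ve)}\Pi_0r^2b_1b_2^{-1/2}s^{-1}$. This is at most $Q^{O(\ve)}\Pi_0r^2H^{1/6}$, since $b_1/\sigma\le H^{1/6}$.

\emph{Case $b_1>\rho_0^{1/3}$.} Put $s_i(\rho)=\min((\rho/b_i)^{1/2},\rho^{1/3})$. Let $\rho$ be the least number at least $\rho_0$ such that $s_i(\rho)|\partial_iv(z)|\le H\rho$ for both $i$, and split dyadically in $\rho$. Then $\rho\le\rho_0^{3/4}\le1/H$, and $v$ lies in a bounded dilate of the body $B(z)$ in \eqref{moment}.

In each cell, a given $v$ is counted on a set of relative measure $\ll\ell r^2/\rho$. If $\rho>\rho_0$, this holds because $|\partial_iv|\asymp H\rho/s_i$ for some $i$. If $\rho=\rho_0$, then $|\partial_i^2v|\asymp H\rho/s_i^2$ for both $i$. So for each dyadic $\theta$, the part where $\max_is_i|\partial_iv|\asymp\theta H\rho$ has relative measure $\ll\min(\theta^2,\theta\cdot r^2/(\theta\rho))$.

Finally $\rho^4(s_1s_2)^{-3}\ll\rho_0$. This is clear if $\rho=\rho_0$, and otherwise the left side is at most $(\rho/s_i)^2\ll r^2$ for some $i$. Multiplying \eqref{moment} by $\ell r^2/\rho$ gives the result.
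\end{proof}

\subsection{Proof of Theorem~\ref{quant} modulo Proposition~\ref{key}}
Assume $H_1\ge\dots\ge H_n$. A product of Fej\'er kernels gives a trigonometric polynomial $\Psi\ge0$ that is at least $1$ when all $\|u_j\|\le2/H_j$. Its frequencies satisfy $|a_j|\le H_j$, and its coefficients are $O(1/\Pi)$. If $H_1\le Q^{1/n^2}$, the theorem follows from van der Corput's bound $\int_Ie^{2\pi iq\,a\cdot f}\ll Q^{-1/n}$ for $a\ne0$, applied to the original curve.

So let $H_1>Q^{1/n^2}$, and cover $I$ by $O(Q^\ve)$ intervals $I_0$. Put $H=H_2$ and $r=(QH)^{-1/2}$. Take a maximal $r$-separated set $\mathcal X\subset G_0\cap I_0$ and a smooth bump function $\vartheta\ge1_{[-1,1]}$. The part of our set in $G_0\cap I_0$ has measure at most
\[
\sum_{q\in A}\sum_{x'\in\mathcal X}\int\vartheta\Big(\frac{x-x'}r\Big)\Psi(qf(x)-\gamma)\,dx .
\]
The frequency $a=0$ contributes $O(|I_0|\#A/\Pi)$. The higher derivatives of $a\cdot f$ are $\ll|a\cdot f'(x')|+H$. Hence integration by parts makes the terms with $|a\cdot f'(x')|\ge Q^\ve Hr$ negligible.

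The other terms sum to $\Pi^{-1}\sum_{q\in A}\widehat\nu(q)$, where $\nu$ is a measure on $\R/\Z$ that does not depend on $q$. Each remaining pair $(x',a)$ contributes to $|\nu|$ a mass $O(r)$ within $O(Q^\ve/Q)$ of $a\cdot f(x')$. The large sieve inequality gives
\[
\sum_{q\le2Q}|\widehat\nu(q)|^2\ll Q\,(|\nu|\times|\nu|)\{\|\theta-\theta'\|\le1/Q\}\ll Q\int_{G_1^2}N(z)\,dz ,
\]
where $N$ is formed with $CQ^\ve H_j$ in place of $H_j$. In the last step we used that $G_1$ fills most of the $r$-neighbourhood of each $x'$.

Proposition~\ref{pairs} applies, since $\Pi_0H^{-1/2}\le\Pi H_1^{-1/2}\le Q^{1-1/(4n^2)}$. It bounds the right side by $Q^{O(\ve)}\Pi_0H^{-3/13}\le Q^{O(\ve)}\Pi H_1^{-3/13}$. By the Cauchy--Schwarz inequality, these terms contribute at most $(\#A/\Pi)^{1/2}Q^{O(\ve)}H_1^{-3/26}$. Summing over $I_0$ and using \eqref{special} proves the theorem when $\ve$ is small. \qed

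\section{Proof of Proposition~\ref{key}}

\subsection{An extremal configuration}
We treat the levels in the order $M=4,3,2$. Suppose that the proposition fails at level $M$ along a sequence $Q\to\infty$. At level $2$ we give each configuration a \emph{generation} $g\le J$ with $Z\subset G_g^2$. Put $\Gamma=\ell^{3/4}$ and
\[
\cF=\chi-\Phi+\Gamma K^2-C\Gamma k-\ve(t_1+t_2)-g\ell^{1/8},
\]
where $C=C(n)$ is large and the last term is omitted for $M\ge3$. Choose a configuration for which $\cF$ is within $1$ of its supremum. We may assume that $\cF$ exceeds a large multiple of $\ve\ell$. As $\cF\le O(\ell)-g\ell^{1/8}$, we have $g<J$. Passing to a subset of $Z$ of proportion $\theta$ lowers $\cF$ by $O(\log(1/\theta))$, and we use this freely for pigeonholing.

The \emph{shift} by $\sigma$ adds $\sigma$ to $\beta$ and to every $h_j$. It dilates $B(z)$ by $e^\sigma$. So it adds $K\sigma$ to $\chi$, and adds $0$, $(k+1)\sigma$, $(2k+1)\sigma$ to $\Phi^0,\Phi^1,\Phi^2$ respectively. It does not change $L$, $\alpha_j$, $U_i$ or $\mu$.

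After passing to a positive proportion of $Z$, we have the following four properties.

\smallskip
(a) \emph{We have $V>0>V^*$, each by a large multiple of $\ve\ell$.} This follows from \eqref{obs}, since $\Phi\ge\max(0,V^*,V+V^*)-O(1)$. In particular $y$ is far below $C_1\ell$.

(b) \emph{We have $h_k\ge\Gamma$, unless $M\ge3$ and $k=3$.} Otherwise (a) shows that $k\ge3$ and that $k$ is in neither chain. Replace $k$ by $k-1$ and $W_z$ by $W_z\cap\V_{k-1}$. This lowers $\chi$ by at most $2h_k+O(1)$, so the term $-C\Gamma k$ makes $\cF$ increase.

(c) \emph{We have $\chi_z(W_z)=\chi+O(1)$, and no other $W$ of dimension $K$ has $\chi_z(W)\ge\chi-\Gamma$.} The first claim is immediate from extremality. For the second, note that
\[
(\dim(W+W_z))^2+(\dim(W\cap W_z))^2\ge2K^2+2 .
\]
By \eqref{super}, one of these two subspaces would increase $\cF$ by $\Gamma/2-O(1)$. Consequently, points of $Z$ within $\exp O(\ell^{1/2})$ cells of each other carry the same subspace.

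(d) \emph{For $M+1\le k'<k$,}
\begin{equation}\label{tail}
\dim(W_z\cap\V_{k'})\le\min\Big\{1+\frac{(K-1)k'}k,\ \frac{K(k'+1)}{k+1}\Big\}.
\end{equation}
To see this, lower $h_{k'+1},\dots,h_k$ by a large constant $T$. This lowers $\chi$ by at most $(K-\dim(W_z\cap\V_{k'}))T+O(1)$. Then shift by $\sigma=(k-k')T/k$, which makes the total change of $\Phi$ at most $\sigma$. Alternatively, shift by $(k-k')T/(k+1)$, which makes it at most $0$. Extremality gives the two bounds.

\subsection{Dealing with the boundary}\label{bdry}
Define $\pi\in[0,1]$ and $\bar\Phi\le\Phi$ by
\[
\bar\Phi=\begin{cases}\pi\Phi^1+(1-\pi)\Phi^2,\quad\pi=(2k+1-K)/k,&\text{if }K>k,\\\pi\Phi^1+(1-\pi)\Phi^0,\quad\pi=K/(k+1),&\text{if }K\le k.\end{cases}
\]
Put $E=\chi-\bar\Phi$, $\bar\Lambda=\pi\Lambda_1+(1-\pi)\Lambda_0$, $\delta=\mu-U_1$ and $\Delta=\frac12(L+U_2-U_1)$. Then
\[
\Phi^1=V+y-\delta+\Lambda_1c,\qquad V-V^*=2\Delta-y,\qquad\delta\le2\Delta.
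\]
Shifting upwards leaves $E$ unchanged. When shifting downwards, we delete the last index as soon as its $h_j$ reaches $0$, intersect the subspaces with the smaller space, and keep $\pi$ fixed. Suppose we are on the wall and $V\ge0$. Then only indices greater than $M+1$ are deleted, so $\delta$ and $\Delta$ do not change. By \eqref{tail}, $E$ decreases by at most $O(1)$.

\begin{lemma}\label{transfer}
Let $M\le3$. Consider a configuration on the wall that satisfies \eqref{tail}, with $V>0>V^*$ if $K\le k$. If
\begin{equation}\label{input}
E\lesssim\pi\delta-\bar\Lambda c-m
\end{equation}
for some $m\ge0$, then $E\lesssim-\frac25m$.
\end{lemma}

\begin{proof}
We may assume that $\delta>0$, so that $\Delta>0$. Let primes refer to level $M+1$, and put $\hat\delta=\min\{\Delta,\ \delta'-(\Lambda_1'-\Lambda_0')c\}$. Along the shifts just described, the proposition at level $M+1$ gives
\[
\chi\lesssim\Lambda_0'c+\max(0,\ V+y-\hat\delta,\ V+V^*).
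\]
We claim that
\begin{equation}\label{second}
E\lesssim\pi(\delta-\hat\delta)+(\Lambda_0'-\bar\Lambda)c .
\end{equation}
If $K>k$, shift to $V=2\Delta-\hat\delta>0$. There the last two entries of the maximum are equal and nonnegative, and \eqref{second} follows. If $K\le k$, shift to $V+y=\hat\delta$, where the maximum is $0$. Should $V$ reach $0$ first on the way down, then $y\ge\hat\delta$ and $V^*<0$ at that point, and \eqref{obs} gives \eqref{second}.

Now average \eqref{second} and \eqref{input} with weights $\theta$ and $1-\theta$, where $\theta\le\frac35$. If $\hat\delta=\Delta$, we need $\delta\le\theta\Delta$ and $\theta\Lambda_0'\le\Lambda_0$. Otherwise we need $\delta\le\theta\delta'$ and $\theta\Lambda_i'\le\Lambda_i$ for $i=0,1$.

For $M=2$ take $\theta=\frac35$ in the first case and $\theta=\frac47$ in the second. On the wall,
\[
\delta=\tfrac{11}{20}L-\tfrac45t_2-\alpha_3,\qquad\Delta=L-\tfrac32t_2-\tfrac12\alpha_3,\qquad\delta'=\min\{2\Delta,\ \tfrac{19}{20}L-\tfrac{27}{20}t_2-\tfrac{21}{20}\alpha_3\}.
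\]
The required inequalities follow from $t_2\le L/2$ and $4t_2\ge L-\alpha_3$.

For $M=3$ take $\theta=\frac{27}{50}$. On the wall $U_1=6t_1+3\alpha_4-\alpha_3$, and always $U_2\ge2L-3t_2+\frac23(L-\alpha_3-3t_2)$. Hence
\begin{gather*}
\delta\le\tfrac94t_1-\tfrac{27}{20}t_2-\tfrac35\alpha_4+\tfrac12\alpha_3,\qquad\delta'=\tfrac{10}3t_1-\tfrac53t_2-\tfrac23\alpha_4+\tfrac12\alpha_3,\\
\Delta\ge\tfrac{13}3t_1-\tfrac52t_2+\tfrac13\alpha_4+\tfrac16\alpha_3 .
\end{gather*}
The required inequalities follow from $t_1\le t_2$ and $\alpha_3\le\alpha_4$.
\end{proof}

We now show that the extremal configuration satisfies
\begin{equation}\label{interior}
t_1\ge10\ve\ell,\qquad\text{and}\qquad(M+1)t_1+\alpha_{M+1}-L\ge10\ve\ell\quad\text{if }k>M.
\end{equation}
If not, decreasing $t_1$ and thinning $Z$ brings us to $t_1=0$ or to the wall, with errors $O(\ve\ell)$.

If $t_1=0$, then $U_1\ge2L$, and $U_1\ge\frac52L-\frac12\alpha_3$ when $k\ge3$. So $\delta\le0$. On the wall of level $4$ we have $\delta\le\alpha_4+\frac12\alpha_3-\frac53\alpha_5\le0$. In both cases (a) and \eqref{obs} give $\chi\lesssim V\lesssim\Phi^1$, a contradiction.

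On the other walls, shift up to $V^*=0$ if $K>k$, and down to $V=0$ if $K\le k$. Then \eqref{obs} gives \eqref{input} with $m=0$. Lemma~\ref{transfer} yields $E\lesssim0$, again a contradiction.

\subsection{Local moves}\label{local}
Pass to a subsequence along which $k$ and $K$ are constant and each $L-\alpha_j-jt_i$ is either bounded below or tends to $-\infty$. Let $m_i\in[2,M]$ be the last index for which it is bounded below. Put $m=\max m_i$ and $m'=\min m_i$. At $z$ we use the coordinates
\[
u_0=e^{-\beta}v(z),\qquad u_{ij}=e^{-\beta-jt_i}\partial_i^jv(z)\ \ (1\le j\le m_i),\qquad e^{-h_j}a_{ij}\ \ (j>m_i).
\]
The first two kinds are the \emph{chain coordinates}, of degrees $0$ and $j$, with basis vectors $\be_0$ and $\be_{ij}$. In these coordinates $B(z)$ is comparable to the unit cube. If $\omega(z)$ is the Pl\"ucker vector of an integral basis of $W$, then $\chi_z(W)=-\log|\omega(z)|+O(1)$.

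By \eqref{interior}, differentiation in the rescaled variable $e^{t_i}x_i$ acts on the coordinates as $N_i+o(1)$. Here $N_i$ is the shift $\be_{im_i}\mapsto\dots\mapsto\be_{i1}\mapsto\be_0\mapsto0$, and it kills the other basis vectors. A subspace is invariant under a combination $N$ of $N_1,N_2$ exactly when $N\omega=0$.

A \emph{move} changes $\beta$ by $T\dot\beta$ and $t_i$ by $T\dot t_i\le0$, and keeps one point of $Z$ in each occupied new cell. Dots denote changes divided by $T$, up to $O(1/T)$. The logarithmic sides of the box change at the rates $d_0=\dot\beta$ and $d_{ij}=\dot\beta+j\dot t_i$. All moves below have $d_{im_i}\le0$, so they preserve the level.

The function $\Phi$ is a maximum of forms, each changing at a rate $\sum wd+\Lambda\dot c$. The sum runs over the chain coordinates, and the weights $w$ lie in $[0,1]$. For $\Phi^0$ all weights are $0$, and for $\Phi^2$ all are $1$. For $\Phi^1$ the nonzero weights are:
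\begin{itemize}
\item level $2$: $w_0=\frac34$, and $w_{i1}=\frac45$ for one $i$;
\item level $3$: $w_0=\frac35$ and $w_{i1}=w_{i2}=\frac9{20}$ for both $i$; or, for the \emph{pure form}, weight $1$ on $u_0$ and on one whole chain;
\item level $4$: $w_0=w_{i1}=1$ and $w_{i2}=\frac13$ for one $i$.
\end{itemize}
Suppose that a move with $\dot t_1+\dot t_2<0$ satisfies
\begin{equation}\label{win}
\dot\chi\ge\sum wd+\Lambda\dot c\qquad\text{for every form}.
\end{equation}
Then for large $T$ the term $-\ve(t_1+t_2)$ makes $\cF$ increase, which is a contradiction.

Below we split the Grassmannian into finitely many Borel classes, according to the move prescribed. Take a weak limit of the distributions of the $W_z$, $z\in Z$, in the above coordinates. Some class has a compact subset of positive mass. Choose the constant $T$ large in terms of this subset. Then keep only the $z$ for which $W_z$ lies in a neighbourhood of it that is small in terms of $T$. A proportion of $Z$ bounded below independently of $T$ survives. By continuity, we may compute $\dot\chi$ for a subspace $W_0$ of the class.

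Always $\dot c\le0$. By (c), all points of $Z$ in a new cell share their subspace and have $|\omega|\asymp e^{-\chi}$. If $N_2\omega\ne0$ on the class, then near each point some coordinate of $e^\chi\omega$ is bounded and has rescaled $x_2$-derivative $\gg1$. So each column of a new cell contains $O(1)$ points, and $\dot c\le\dot t_2$. The same holds with the indices exchanged. If $N_1\omega$ and $N_2\omega$ are independent, then two coordinates have Jacobian $\gg1$. The area formula and B\'ezout's theorem then give $O(1)$ points per new cell, so $\dot c\le\dot t_1+\dot t_2$.

\smallskip
\emph{Class 0: all $u_{ij}$ vanish on $W_0$, for some $i$.} Take $\dot t_i=-1$ and change nothing else. Then $\dot\chi=0$ and \eqref{win} holds.

In the other classes let $p_i$ be the last $j$ such that $u_{ij}$ does not vanish on $W_0$. If $W_0$ is $N_i$-invariant, then it contains $\be_0$ and all $\be_{ij}$ with $j<p_i$.

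\smallskip
\emph{Class 1: $W_0$ is invariant under $N_1$ and $N_2$.} Take $\dot\beta=1$ and $\dot t_i=-1/p_i$. Then $\dot\chi=\sum d_+\ge\sum wd$.

\smallskip
\emph{Class 2: $W_0$ is invariant under exactly one $N_i$, say $N_1$.} Take $\dot\beta=1$, $\dot t_1=-1/p_1$ and $\dot t_2=-\frac12$, so that $\dot c\le-\frac12$. Only the second chain can cause a loss, and \eqref{win} follows from
\[
w_{21}+\sum_{3\le j\le m_2}(j-2)(1-w_{2j})\le\Lambda .
\]
This holds for every form listed above. The same argument applies to $N_2$.

\smallskip
In the last two classes take $\dot t_1=\dot t_2=-1$ and $\dot\beta=p$, so that $d=p-j$ in degree $j$.

\smallskip
\emph{Class 3: $W_0$ is invariant under no nonzero combination.} Here $\dot c\le-2$, and trivially $\dot\chi\ge-\sum(-d)_+$. So we need $\sum wd+\sum(-d)_+\le2\Lambda$. The following table gives $p$ and upper bounds for the left side, each of which is at most $2\Lambda$.
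\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|ccc}
&p&\Phi^0&\Phi^1&\Phi^2\\\hline
M=2&4/3&4/3&13/5&2\\
M=3&7/4&3&9/2\ (\text{pure form: }4)&13/4\\
M=4,\ m'\ge3&12/5&22/5&25/3&6\\
M=4,\ m'=2&2&3&6&4
\end{array}
\]

\emph{Class 4: $W_0$ is invariant under $N=\xi_1N_1+\xi_2N_2$ with $\xi_1\xi_2\ne0$, but not under $N_1$ or $N_2$.} Here $\dot c\le-1$. Consider the limit of $W_0$ as $T\to\infty$ under the flow that multiplies each chain coordinate by $e^{-dT}$. This limit is graded and $N$-invariant. If $r_j$ is the dimension of its projection to degree $j$, then $\dot\chi\ge\sum r_j(p-j)$. Since $N$ is injective in degrees at least $2$, we have $r_1\ge r_2\ge\cdots$. Moreover $r_0=1$ if $r_1=2$, or if $r_j>0$ for some $j>m'$. Therefore
\[
-\dot\chi\le\Big(\sum_{j=0}^m(j-p)\Big)_++\Big(\sum_{j=1}^{m'}(j-p)\Big)_+ .
\]
We need $\sum wd-\dot\chi\le\Lambda$.

For $M=4$ take $p=(m+1)/2$ if $m=m'$, and $p=m/2$ otherwise. Then $\dot\chi\ge0$, and $\sum wd$ is at most $\frac{25}6$ for $\Phi^1$ and at most $\frac52$ for $\Phi^2$.

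For $M=3$ and $m'=2$ take $p=\frac32$. Then $\dot\chi\ge0$ and $\sum wd\le\frac32$ for every form. For $M=3$ and $m'=3$ take $p=\frac74$. Then $\dot\chi\ge-\frac34$, and $\sum wd$ equals $\frac32$ or $1$ for $\Phi^1$ and $\frac14$ for $\Phi^2$. This completes the proof at levels $4$ and $3$.

Now let $M=2$. If $u_{12}$ and $u_{22}$ vanish on $W_0$, take $p=1$. Then $\dot\chi\ge0$ and $\sum wd\le1$. Otherwise take $p=2$, so that
\begin{equation}\label{rates}
(\dot\Phi^0,\dot\Phi^1,\dot\Phi^2)\le(-1,1,3).
\end{equation}
Choose $v\in W_0$ with a nonzero component of degree $2$. Since $Nv\in W_0$, we have $\dot\chi\ge1$. If $\be_0\in W_0$, then $\dot\chi\ge3$ and we are done.

By (b), we may follow a move by a shift of size $O(T)$. By linear programming duality, the best such shift makes the rate of $\chi-\Phi$ at least the minimum of $\dot\chi-\sum\theta_i\dot\Phi^i$. The minimum is over probability vectors $(\theta_0,\theta_1,\theta_2)$ with $(k+1)\theta_1+(2k+1)\theta_2=K$. Every such vector satisfies
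\begin{equation}\label{lambda}
\theta_2-\theta_0\le\lambda:=\frac{K-k}{k+1}.
\end{equation}
By \eqref{rates}, this settles the case $K\le k$.

\subsection{Dealing with the diagonal subspaces}\label{diag}
It remains to treat $M=2$, $K>k$ and $\be_0\notin W_0$. Then $N^2v=0$ for the vector $v$ just chosen, so $u_{12}(v)$ and $u_{22}(v)$ are nonzero and of opposite signs. The model is the space of functions $P(x_1)-P(x_2)$, for which $\chi_z$ is large along a whole curve. We follow such curves as far as they go.

Use the rescaled variables $X=e^{t_1}x_1$ and $Y=e^{t_2}x_2$, centred at $z\in Z$, and write $e^{-\beta}v=P(X)-R(Y)$. All lengths now refer to these variables. Put $D_0=\min(t_1,3t_1+\alpha_3-L)\ge10\ve\ell$, omitting the second entry if $k=2$. Let $|v|_z$ be the maximum of
\[
e^{-t_1}|P'|,\quad|P''|,\quad e^{-t_2}|R'|,\quad|R''|,\quad e^{-h_j}|a_{ij}|\ \ (j\ge3),
\]
evaluated at $z$. On the complex discs of radius $e^{D_0}$ we have $|P'''|,|R'''|\ll e^{-D_0}|v|_z$. For a large constant $C$ put
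\[
\mathcal Z(W)=\{z':\ |\omega(z')|\le Ce^{-\chi}\text{ and }|v(z')|\le Ce^\beta|v|_{z'}\text{ for all }v\in W\}.
\]
This is a semialgebraic set of bounded complexity, so it has $O(1)$ connected components.

The distance from $\be_0$ to $W_z$ is $\gg1$. So on $W_z$ the coordinate $u_0$ is a bounded combination of the others. By Taylor's formula, there is a point $z^*\in\mathcal Z(W_z)$ within $O(1)$ of $z$. Let $a(z)$ be the minimum of $a_{\max}:=Q^{-3\ve}e^{D_0}$ and the largest distance from $z^*$ to a point of its component.

For $b\ge1$, let $\st_b$ be the state with parameters $\beta+2\log b$ and $t_i-\log b$, and let $A_b$ be the intersection of $W_z$ with its box at $z$. For $b\le a_{\max}$, up to constants $A_b$ is given by $|v|_z\le1$, $|P'(0)|,|R'(0)|\le b$ and $|P(0)-R(0)|\le b^2$.

\begin{lemma}\label{arc}
Suppose that $a(z)$ is large. There is a real analytic function $\phi$, holomorphic on a disc of radius $\asymp e^{D_0}$, such that
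\[
\phi(0)=O(1),\qquad\phi'=\varsigma\big(1+O((1+|X|)e^{-D_0})\big),\qquad|\varsigma|\asymp1,
\]
with the following properties. For every large $b\le a(z)$ we have $\log\operatorname{vol}A_b\ge\chi+\log b-O(1)$. Moreover, on some interval of length $\asymp b$ on which $|X|\asymp b$,
\begin{equation}\label{small}
|P(X)-R(\phi(X))|\ll1\qquad\text{for all }v\in A_b.
\end{equation}
Finally, within distance $O(a_{\max})$ of $z$, each column contains $O(1)$ points of $Z$ with subspace $W_z$.
\end{lemma}

\begin{proof}
There is $v_0\in W_z\cap B(z)$ for which $P_0''$ and $R_0''$ are $\gg1$ in modulus and of the same sign, say positive. By the Morse lemma, $P_0-R_0=\zeta_1(X)^2-\zeta_2(Y)^2+O(1)$. The $\zeta_i$ are holomorphic, with $\zeta_i(0)=O(1)$ and with derivatives constant up to a factor $1+O((1+|\cdot|)e^{-D_0})$. So within distance $O(a_{\max})$ of $z$, the points of $\mathcal Z(W_z)$ satisfy $\zeta_2(Y)=\pm\zeta_1(X)+O((1+|X|)^{-1})$. This gives the last claim.

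A path in $\mathcal Z(W_z)$ from $z^*$ out to distance $a(z)$ follows one branch after it last leaves a large fixed disc. Let $\phi=\zeta_2^{-1}\circ(\pm\zeta_1)$ be this branch. For each $X$ in an interval as stated, there is a point $z'=(X,\phi(X)+O(1/b))$ in $\mathcal Z(W_z)$. Since $|R'|\ll b$ there for $v\in A_b$, we get \eqref{small}.

Finally, $W_z\cap B(z')$ has volume $\gg e^\chi$, lies in a bounded dilate of $A_b$, and satisfies $|P'(X)|\ll1$. On the other hand $|P_0'(X)|\asymp b$. Taking the convex hull with $\pm v_0$ multiplies the volume by $\gg b$.
\end{proof}

At a cost $O(\log\ell)$, assume that either $a(z)=a=a_{\max}$ for all $z$, or $a\le a(z)<\min(2a,a_{\max})$ for all $z$.

\smallskip
\emph{Step 1: short curves.} Suppose that $a\le\exp\ell^{1/3}$. Then each subspace belongs to $O((1+a)^2)$ points of $Z$. The move of Class~3 with $T=\ell^{1/2}$ increases $\cF$ by $2\ve T-O(\ell^{1/3})$, a contradiction. So $a>\exp\ell^{1/3}$. We may also assume that all the slopes $\varsigma$ have the same sign.

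\smallskip
\emph{Step 2: the curves are far apart.} Let $b(z)$ be the distance from $z$ to the nearest point $z'\in Z$ in the same column with a different subspace. By (c), $b(z)\ge\exp\ell^{1/2}$. Suppose that $b(z)<a$ for half of $Z$, and pigeonhole so that $b(z)\asymp b\le a$. A square of side $b$ contains $O(b)$ such points. So these points occupy $\gg\#Z/(b\ell)$ squares.

Consider one such pair $z,z'$. After division by $b$, the two arcs given by Lemma~\ref{arc} are within $o(1)$ of segments of two distinct lines whose slopes have the same sign. No nonzero polynomial $P(X)-R(Y)$ vanishes on two such lines. Indeed, if $R$ were nonconstant, the leading coefficients would force equal slopes, and then $R$ would be periodic. By compactness and \eqref{small}, the elements of $W_z\cap W_{z'}\cap A_b$ therefore lie in $O(1)B(z'')$ for every $z''$ in the square.

We now form two candidates, each of cost at most $c-\log b+O(\log\ell)$. The first uses $W_z+W_{z'}$ in the state $\st_b$, with one point per square. The second uses $W_z\cap W_{z'}$ in the original state, with $\gg b^2$ points of $G_{g+1}^2$ per square. Up to $O(\log\ell)$, their values of $\Phi$ are at most $\Phi+3\log b$ and $\Phi-\log b$, by \eqref{rates}. By \eqref{super} in the state $\st_b$, their values of $\chi$ sum to at least $2\chi+2\log b-O(1)$. As in (c), pigeonholing shows that one of them increases $\cF$ by $\Gamma-o(\Gamma)$, a contradiction.

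Hence $b(z)\ge a$ for half of $Z$, and so $Z$ meets $\gg\#Z/a$ squares of side $a$. Keep one point in each. With $s=\log a$, we obtain a configuration in the state $\st_a$, with $\chi$ replaced by $\chi+s-O(1)$ and $c$ by $c-s+O(\log\ell)$. Put $D=D_0-s\ge3\ve\ell$.

\smallskip
\emph{Step 3: prolonging the curves.} Suppose that $a<a_{\max}$ and
\begin{equation}\label{cond}
2s/D\le\max\{1,\ 17/(20\lambda)\}.
\end{equation}
Put $T=\ell^{1/4}$ and $\nu=\frac32+s/D=O(1)$. For $v\in A_a$, the function $F=P-R\circ\phi$ is $O(e^{2D_0})$ on a disc of radius $\asymp e^{D_0}$, and it satisfies \eqref{small}. Since $2D_0/D=2\nu-1$, the two-constants theorem gives $|F|\ll e^{(2\nu-1)T}$ for $|X|\le4ae^T$. By Cauchy's estimate, $|F'|\ll1$ for $|X|\le2ae^T$.

Fix $X\in[ae^T,2ae^T]$. On $A_a$ we have $|P'(X)|\ll ae^T$. So the $v\in A_a$ with $|P'(X)|\le e^{(\nu-1)T}$ have volume $\gg e^{\chi+(\nu-2)T}$. For these $v$, the bound on $F'$ gives $|R'(\phi(X))|\ll e^{(\nu-1)T}$. Comparing with $|P'(0)|,|R'(0)|\ll a$ by Taylor's formula, we get $|P''(X)|,|R''(\phi(X))|\ll e^{-T}$. These are the conditions defining the box at $(X,\phi(X))$ after the move $\dot\beta=2\nu-1$, $\dot t_i=-\nu$ from the original state. Thus $\dot\chi\ge\nu-2$ along the prolonged arc.

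Each arc supplies points of $G_{g+1}^2$ in $\gg ae^{(1-\nu)T}$ new cells. Each new cell meets $O(e^{2T})$ arcs. Each subspace accounts for $O(1)$ arcs, because $a<a_{\max}$. Suppose that half of the incidences occurred in cells met by arcs with different subspaces. Then the argument of (c) would increase $\cF$ by $\Gamma-O(T)$. So the number of cells is comparable to the number of incidences. Hence $\dot c\le-\nu-1$, with a total error $O(\log\ell)$, and
\[
(\dot\Phi^0,\dot\Phi^1,\dot\Phi^2)\le(-\nu-1,\ \nu-\tfrac{57}{20},\ 3\nu-6).
\]
It follows that
\[
\dot\chi-\sum\theta_i\dot\Phi^i\ge2\theta_0+\tfrac{17}{20}\theta_1+\theta_2-(\theta_2-\theta_0)\,2s/D\ge0,
\]
by \eqref{lambda} and \eqref{cond}. After the best shift, $\cF$ has increased by $2\ve\nu T-O(\ell^{1/8})$, a contradiction.

\smallskip
\emph{Step 4: long curves.} In the remaining cases, either \eqref{cond} fails or $D=3\ve\ell$. Either way,
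\begin{equation}\label{long}
D\le2s\qquad\text{and}\qquad\tfrac{17}{20}D\lesssim2\lambda s .
\end{equation}
We show that $E\lesssim0$, which is the final contradiction. Put $\lambda_0=1-\pi=(K-k-1)/k$, so that $\lambda=\lambda_0+\pi/(k+1)$.

For $0\le d\le2s$, let $\st(d)$ be the state $\st_a$ with $\beta$ decreased by $d$. By \eqref{small}, the pure elements of $A_a$ lie in a bounded dilate of the box of $\st(2s)$. By \eqref{rates}, the configuration of Step~2 has $E$ replaced by $E_0\ge E-2\lambda_0s-O(\log\ell)$.

Suppose first that $D=t_1-s$. Shift upwards until $V^*=6s$ in the state $\st(0)$. Then $V^*\le0$ in the state $\st(2s)$, and the refined form of \eqref{obs} gives $\chi\lesssim V$. Since $y\ge V^*/(k+1)$, this gives
\[
E_0\lesssim\pi(\delta-y)-6\lambda_0s\le\pi\delta-6\lambda s .
\]
In the state $\st(0)$ we have $\delta=3t_1-\frac9{20}L-\frac45t_2\le\frac{13}{10}t_1=\frac{13}{10}D$. So $E\lesssim\frac{13}{10}D-4\lambda s\lesssim0$ by \eqref{long}.

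Otherwise $k\ge3$ and $\st(D)$ lies on the wall. Let $d=\min\{2s,\ 3t_2+\alpha_3-L-s\}\ge D$, and let $d'\le d$. In the state $\st(d')$, the oscillation of $R$ is controlled by $R'(0)$ and $R''(0)$. Shrinking the bounds for these two forms by $e^{-d'}$ cuts out a part of $A_a$ of relative volume $\gg e^{-2d'}$. By \eqref{small}, this part lies in a bounded dilate of the box of $\st(d')$. So in that state we may take $\chi+s-2d'-O(1)$ in place of $\chi$. For $d'=D$ we obtain a configuration on the wall, with $E$ replaced by
\[
E_1\ge E-2\lambda_0s+\big(\tfrac{69}{20}\lambda_0-\tfrac9{20}\big)D-O(\log\ell).
\]

Let $V$ and $V^*$ now refer to $\st(D)$, and put $m_0=3(2s-D)+(2s-d)$. In the state $\st(d)$ the value of $V$ is smaller by at least $3(d-D)$. In the state $\st(2s)$ the value of $V^*$ is smaller by at least $m_0$. Shift by the $\sigma$ that makes $V^*=m_0$. By (a), $(k+1)\sigma\ge3s$. The refined form of \eqref{obs}, applied in the state $\st(d)$, gives
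\[
\chi+s-2d+K\sigma\lesssim\big(V-3(d-D)\big)_+ .
\]
The left side is at least $\chi$, which is a large multiple of $\ve\ell$. So the positive part may be dropped. Using $y\ge m_0/(k+1)$ again, we get
\[
E_1\lesssim\pi\delta-\bar\Lambda c-(d-D)-\lambda m_0\le\pi\delta-\bar\Lambda c-4\lambda(2s-D),
\]
where $\delta$ and $c$ belong to the configuration on the wall. Lemma~\ref{transfer} gives $E_1\lesssim-\frac85\lambda(2s-D)$, and so
\[
E\lesssim-\big(\tfrac85\lambda-\lambda_0\big)(2s-D)-\big(\tfrac{49}{20}\lambda_0-\tfrac9{20}\big)D .
\]
By \eqref{long}, $(\frac{17}{20}-\lambda)D\lesssim\lambda(2s-D)$. If $\lambda_0=0$, then $\lambda\le\frac14$, and the right side is $\lesssim-(\frac{24}{25}-\frac9{20})D$. If $\lambda_0>0$, then $\lambda_0\le\lambda\le2\lambda_0$, and the right side is
\[
\lesssim-\tfrac35\big(\tfrac{17}{20}-2\lambda_0\big)D-\big(\tfrac{49}{20}\lambda_0-\tfrac9{20}\big)D=-\big(\tfrac3{50}+\tfrac54\lambda_0\big)D .
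\]
In both cases $E\lesssim0$. This completes the proof of Proposition~\ref{key}, and hence of Theorems~\ref{quant} and~\ref{main}. \qed

\end{document}
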